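\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\n}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\oU}{\operatorname{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
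\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\git}{/\!\!/}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}

\begin{document}

\title{Higher branching of standard modules: the archimedean case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the higher Ext groups in the branching problem for standard
Harish-Chandra modules vanish, for every real reductive group and every
reductive subgroup whose Lie algebra contains no nonzero ideal of the ambient
one. The method also gives a multiplicity one theorem for strongly tempered
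reductive pairs, valid for all real forms and proved without case analysis.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive algebraic group over $\R$, and let $H$ be a
connected reductive $\R$-subgroup. Algebraic groups are identified with their
complex points, and Lie algebras are complex. Fix a Cartan involution $\theta$
of $G$ which preserves $H$, and put $K:=G^\theta$ and $K_H:=H^\theta$.

Let $MAN$ be a cuspidal parabolic subgroup of $G(\R)$, let $\sigma$ be a
discrete series representation of $M$, and let $\nu\in\fa^*$ have real part in
the closed positive chamber. Write $I(\sigma,\nu)$ for the $(\g,K)$-module of
the representation obtained from $\sigma\otimes e^\nu$ by normalized
induction. By a \emph{standard module} we mean a direct summand of some
$I(\sigma,\nu)$. The irreducible tempered modules, the irreducible generic
modules and the standard modules of the Langlands classification are all of
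this form. Every irreducible $(\g,K)$-module is a quotient of a standard
module.

Our main result is the following.

\begin{introtheorem}\label{A}
Assume that $\h$ contains no nonzero ideal of $\g$. Let $V$ be a standard
module of $G$, and let $W^\vee$ be the contragredient of a standard module $W$
of $H$. Then
\[
  \Ext^i_{\h,K_H}(V,W^\vee)=0\qquad\textrm{for all } i>0.
\]
\end{introtheorem}

No sphericity is assumed, so $\Hom_{\h,K_H}(V,W^\vee)$ may have infinite
dimension. For instance, the theorem applies to restriction to any symmetric
subgroup of a simple group, to tensor products, and to restriction to a
principal three-dimensional subgroup. The assumption on $\h$ cannot be
dropped, since principal series have self-extensions when $H=G$. Nor can
``standard'' be replaced by ``irreducible'', as the trivial representation
shows. Applied to the jets of the family $I(\sigma,\nu)$, the theorem shows
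that every homomorphism $I(\sigma,\nu)\to W^\vee$ is the constant term of a
formal power series in $\nu$ of such homomorphisms.

We deduce Theorem \ref{A} from a statement about invariant functionals. If
$\gamma$ is a cocharacter acting on a finite dimensional space $E$, denote by
$\abs{E}_\gamma$ the sum of the absolute values of its weights, counted with
multiplicity. Consider the condition
\begin{equation}\label{ST}
 \abs{\g}_\gamma>2\abs{\h}_\gamma\quad
 \textrm{for every nontrivial cocharacter $\gamma$ of $H$.}\tag{ST}
\end{equation}
It depends only on the complex pair. For split groups it is the usual
criterion for strong temperedness. Its non-strict form is the temperedness
criterion of Benoist and Kobayashi \cite{BK}.

\begin{introtheorem}\label{B}
Assume \eqref{ST}. Then $H_i(\h,K_H;V)=0$ for every standard module $V$ of $G$
and every $i>0$.
\end{introtheorem}

To state the application to uniqueness, identify $\g$ with its dual and
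consider a second condition on the complex pair:
\begin{equation}\label{MF}
 \textrm{for general $x\in\g$, $H$ acts simply transitively on }
 (G\cdot x)\cap\h^\perp.\tag{MF}
\end{equation}

\begin{introtheorem}\label{C}
Assume \eqref{ST}.
\begin{enumerate}
\item If $G/H$ is spherical, then $\dim\Hom_{\h,K_H}(I(\sigma,\nu),\C)$ is
finite and independent of $\nu$ in the closed positive chamber.
\item If \eqref{MF} holds, then this dimension is at most one. Consequently
\[
   \dim\Hom_{H(\R)}(\pi,\C)\leq 1
\]
for every irreducible Casselman--Wallach representation $\pi$ of $G(\R)$.
\end{enumerate}
\end{introtheorem}

The proof computes the dimension in (1) exactly; see \eqref{formula}. By the
work of Knop \cite{Kn}, \eqref{MF} holds when a Borel subgroup has an open
orbit on $G/H$ with trivial stabilizers and the little Weyl group of $G/H$ is
the whole Weyl group. Both conditions hold for
\[
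  (\GL_{n+1}\times\GL_n,\ \GL_n)\quad\textrm{and}\quad
  (\SO_{n+1}\times\SO_n,\ \SO_n)
\]
(see \cite[Section 14]{NV} for \eqref{MF}). Modulo the common center, they
also hold for the pairs
\[
 (\GL_4\times\GL_2,\ \GL_2\times\GL_2)\quad\textrm{and}\quad
 (\GSp_6\times\GSp_4,\ \mathrm G(\mathrm{Sp}_4\times\mathrm{Sp}_2))
\]
of Wan and Zhang \cite{WZ}. Theorem \ref{C} applies to all real forms of these
pairs, and to the complex groups viewed as real groups.

Jiang, Sun and Zhu \cite{JSZ} reduced the uniqueness of archimedean Bessel
models to the corank one case. That case is the theorem of Sun and Zhu
\cite{SZ}, obtained for general linear groups also by Aizenbud and Gourevitch
\cite{AG}. Those proofs study invariant distributions and use the structure of
the classical groups. Other strongly tempered models have been treated one
family at a time, most recently in \cite{Ge1,Ge2,GMZ}. Theorem \ref{C} derives
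uniqueness for reductive $H$ from a property of the moment map.

Prasad \cite{Pr} proposed the study of Ext groups in branching problems, and
conjectured their vanishing for generic representations of corank one pairs.
For $p$-adic general linear groups this was proved by Chan and Savin
\cite{CS}. The tempered case for $p$-adic classical groups is due to Chen
\cite{Ch}. Wu and Zhang \cite{WuZ} treated archimedean general linear groups,
in the smooth category. For Harish-Chandra modules and spherical subgroups,
finite dimensionality of the Ext groups is due to Kitagawa \cite{Ki} and Li
\cite{Li}. Theorem \ref{A} shows that in this algebraic setting, the vanishing
predicted by Prasad holds for arbitrary reductive subgroups.

Two limitations should be noted. Theorems \ref{A} and \ref{B} concern
$(\g,K)$-modules, and we make no assertion about Schwartz homology. Also, $H$
is reductive throughout, so models involving a unipotent subgroup are reached
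only through reductions such as that of \cite{JSZ}.

The proof degenerates the homology of a standard module to the invariant
cohomology of a Koszul complex on a vector bundle over a flag variety of $K$.
This complex is usually not exact, but its invariants are. Condition
\eqref{ST} places all the weights involved inside the window of Teleman's
quantization theorem \cite{Te,HL}, which removes the unstable locus. The same
inequality makes the terms Cohen--Macaulay on the quotient, by a variant of a
criterion of Van den Bergh \cite{VdB}. A symplectic dimension estimate then
forces exactness. The degeneration is familiar from Blattner's formula and from
\cite{AV}. For restriction to a compact subgroup, the principle that
quantization commutes with reduction was used in \cite{Par,HSW}. Stability for
corank one pairs is central to \cite{NV}.

Section \ref{pre} recalls the cohomological construction of standard modules.
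In Section \ref{str} we state three propositions and deduce Theorems \ref{A}
and \ref{B} from them. The first two are proved in Section \ref{alg}. The
third is proved in Section \ref{geo}, using the dimension estimate of Section
\ref{dim}. Theorem \ref{C} is proved in Section \ref{mult}.

\section{Standard modules and fine $K$-types}\label{pre}

\subsection{Notation}
Write $\g=\fk\oplus\p$ and $\h=\fk_H\oplus\p_H$ for the eigenspace
decompositions of $\theta$. For a $\theta$-stable subspace $\mathfrak s$ of
$\g$, put $\mathfrak s_\fk:=\mathfrak s\cap\fk$ and
$\mathfrak s_\p:=\mathfrak s\cap\p$. Fix the trace form of a faithful
representation of $G\rtimes\la\theta\ra$. It identifies the Lie algebra of
each reductive subgroup with its dual. The flag variety of a connected
reductive group $J$ is denoted by $\cB_J$. Put
\[
   c:=\dim\cB_G-\dim H.
\]
We drop the subscript from $\abs{E}_\gamma$ when $\gamma$ is understood.

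\subsection{Cohomological induction}\label{data}
Let $Q=LU$ be a $\theta$-stable parabolic subgroup, with $L$ $\theta$-stable
and defined over $\R$. Let $\bar Q=L\bar U$ be its opposite. Put
\[
 K_L:=L^\theta,\qquad \fl=\fk_L\oplus\p_L,\qquad s:=\dim\fu_\fk .
\]
For an $(\fl,K_L)$-module $X$, let $\cL_j(X)$ be the $j$-th derived Bernstein
functor of $\oU(\g)\otimes_{\oU(\bar\q)}(X\otimes\wedge^{\rm top}\fu)$, as in
\cite[Chapter V]{KV}.

We use the following facts from Vogan's classification. They are in
\cite[Sections 4.3, 4.4, 5.3, 6.5, 6.6 and 8.2]{Vo}, where (V1) is stated in
the dual form; see also \cite[Chapter XI]{KV} and \cite[Section 2]{SV}. To
$(MAN,\sigma)$ one can attach
\begin{itemize}
\item a parabolic subgroup $Q$ as above, with $L$ quasi-split;
\item a $\theta$-stable maximally split Cartan subgroup $C$ of $L$, with Lie
algebra $\fc=\ft\oplus\fa$;
\item a character $\delta$ of $T:=C^\theta$ whose differential vanishes on
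$\ft\cap[\fl,\fl]$.
\end{itemize}
Let $I_L(\delta,\nu)$ be the normalized principal series of $L(\R)$, formed
with a nilradical $\n$ for which $\operatorname{Re}\nu$ is dominant. Then the
following hold.

\smallskip
\noindent(V1) $\cL_j(I_L(\delta,\nu))=0$ for $j\neq s$, and
$\cL_s(I_L(\delta,\nu))\cong I(\sigma,\nu)$.

\smallskip
\noindent(V2) Extend $d\delta$ by zero on $\fa+[\fl,\fl]$. Then
$\lambda:=d\delta+\rho(\fu)$ is a $\theta$-invariant rational character of $L$,
positive on the coroots of $\fu$.

\smallskip
\noindent(V3) $I_L(\delta,\nu)$ is generated by its lowest $K_L$-types. They
form a finite set $\cF(\delta)$ of fine $K_L$-types, independent of $\nu$. The
restriction to $T$ of each $\mu\in\cF(\delta)$ is a sum of Weyl conjugates of
$\delta$.

\smallskip
\noindent(V4) Let $\varphi$ be a highest weight of $\mu\in\cF(\delta)$, and let
$2\rho_c$ be the sum of the positive roots of $\fk_L$. Choose a
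$\theta$-stable positive system for $\fl$, with half sum $\rho_L$, which makes
$\varphi+2\rho_c$ dominant. Then $\rho_L-(\varphi+2\rho_c-d\delta)$ is a
nonnegative combination of positive roots.

\smallskip
These data are fixed from now on. Put $r:=\dim\fa$. Since $L$ is quasi-split,
$\dim\p_L=\dim\cB_L+r$.

\begin{lem}\label{fine}
Let $\gamma$ be a cocharacter of $K_L$, and let $\mu\in\cF(\delta)$. Every
weight of $\gamma$ on $\mu$ has the form $\la d\delta,\gamma\ra+u$, where
\[
   \abs{u}\leq\tfrac14\left(\abs{\p_L}-\abs{\fk_L}\right).
\]
\end{lem}

\begin{proof}
We may assume that $\gamma$ is dominant for $\fk_L$. Every weight of $\gamma$
on $\mu$ is then at most $\la\varphi,\gamma\ra$ for some highest weight
$\varphi$. By (V4), the dominant weight $\varphi+2\rho_c-d\delta$ lies in the
convex hull of the Weyl orbit of $\rho_L$. Its pairing with $\gamma$ is
therefore at most $\frac14\abs{\fl}$. Since
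$\la2\rho_c,\gamma\ra=\frac12\abs{\fk_L}$, we get the upper bound for $u$. The
lower bound follows by replacing $\gamma$ with $\gamma^{-1}$.
\end{proof}

\section{The strategy, and proofs of Theorems \ref{A} and \ref{B}}\label{str}

\subsection{The variety $Z$}
Put
\[
   Z:=K\times^{K\cap\bar Q}\bar\q_\p .
\]
This is a smooth variety of pure dimension $\dim\cB_G+r$. The action map
$\xi:Z\to\p$ is projective. By (V2), $\lambda$ defines an ample equivariant
rational line bundle $\cA_\lambda$ on $Z$. The $K_L$-invariant polynomials on
$\p_L$ give $K$-invariant functions on $Z$, through the projection
$\bar\q_\p\to\p_L$.

Let $N$ be a $K_L$-equivariant coherent sheaf on $\p_L$. Denote by $\cS(N)$ the
$K$-equivariant sheaf on $Z$ whose restriction to $\bar\q_\p$ is the pull-back
of $N\otimes\wedge^{\rm top}\fu_\p$. The functor $\cS$ is exact. Let $\cK$ be
the Koszul complex of the composite $Z\to\p\to\p_H^*$, with
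$\wedge^j\p_H\otimes\cO_Z$ in cohomological degree $-j$. Define
\[
   D(N):=\RG(Z,\cS(N)\otimes\cK)^{K_H}.
\]

\subsection{Three propositions}
The first proposition relates $D$ to Lie algebra homology. A filtration of an
$(\fl,K_L)$-module $X$ is called good if it is $K_L$-stable, bounded below and
exhaustive, $\p_L$ raises degrees by at most one, and $\gr X$ is finitely
generated over $\Sym(\p_L)=\cO(\p_L)$.

\begin{prp}\label{deg}
There is a homological $\delta$-functor $(\Phi_i)_{i\in\mathbb Z}$ on
$(\fl,K_L)$-modules of finite length, with $\Phi_i=0$ for $\abs i$ large, such
that
\begin{enumerate}
\item $\Phi_i(I_L(\delta,\nu))\cong H_i(\h,K_H;I(\sigma,\nu))$;
\item every good filtration of $X$ gives a convergent spectral sequence which
starts from $H^{-i}D(\gr X)$ and abuts to $\Phi_i(X)$.
\end{enumerate}
\end{prp}

The second lets us replace the principal series by modules with simpler
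associated graded sheaves. By a \emph{system of parameters} we mean homogeneous
elements $f_1,\dots,f_r$ of $\cO(\p_L)^{K_L}$ whose common zero set is the
nilpotent cone of $\p_L$. This cone has codimension $r$ \cite{KR}, so they form
a regular sequence. Put
\[
   N_{\mu,f}:=\mu\otimes\cO(\p_L)/(f_1,\dots,f_r).
\]

\begin{prp}\label{summand}
There are a system of parameters $f$, and modules $P_\mu$
$(\mu\in\cF(\delta))$ and $\tilde I\neq0$ of finite length, such that
\begin{enumerate}
\item $P_\mu$ has a good filtration with $\gr P_\mu\cong N_{\mu,f}$;
\item $\tilde I$ has a finite filtration with all quotients isomorphic to
$I_L(\delta,\nu)$;
\item $\tilde I$ is a direct summand of a finite direct sum of modules $P_\mu$.
\end{enumerate}
\end{prp}

The third is the geometric core of the paper.

\begin{prp}\label{van}
Assume \eqref{ST}. For every system of parameters $f$ and every
$\mu\in\cF(\delta)$,
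\[
   H^{i}D(N_{\mu,f})=0\qquad\textrm{for all } i<0.
\]
\end{prp}

\subsection{Proof of Theorem \ref{B}}
By Propositions \ref{deg} and \ref{van}, $\Phi_i(P_\mu)=0$ for $i>0$. Hence
$\Phi_i(\tilde I)=0$ for $i>0$.

Suppose that $\Phi_i(I_L(\delta,\nu))\neq0$ for some $i>0$, and take $i$
maximal. By Proposition \ref{summand}(2), there is an exact sequence
\[
   0\to I_L(\delta,\nu)\to\tilde I\to I'\to0
\]
with $\Phi_{i+1}(I')=0$. Then $\Phi_i(I_L(\delta,\nu))$ embeds in
$\Phi_i(\tilde I)$, a contradiction. By Proposition \ref{deg}(1), the theorem
holds for $I(\sigma,\nu)$, and hence for its direct summands.\qed

\subsection{Proof of Theorem \ref{A}}
Embed $H$ diagonally in $G\times H$. Condition \eqref{ST} for this pair says
that $\abs{\g/\h}_\gamma>0$ for every nontrivial cocharacter $\gamma$ of $H$.
The kernel of the action of $\h$ on $\g/\h$ is an ideal of $\h$ which commutes
with $\h^\perp$. It is therefore an ideal of $\g$, so it is zero. Thus
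\eqref{ST} holds.

The module $V\otimes W$ is standard for $G\times H$, and
\[
  \Ext^i_{\h,K_H}(V,W^\vee)\cong H_i(\h,K_H;V\otimes W)^*
\]
by \cite[Chapter III]{KV}. Theorem \ref{B} now applies.\qed

\section{Proofs of Propositions \ref{deg} and \ref{summand}}\label{alg}

\subsection{The degeneration}
Put $X^\#:=X\otimes\wedge^{\rm top}\fu$, with $\bar\fu$ acting by zero. Inducing
the Koszul resolution of the $(\bar\q,K_L)$-module $X^\#$ gives the standard
complex of $(\g,K)$-modules
\[
 \mathsf C_j(X)=\oU(\g)\otimes_{\oU(\fk)}
 \left(\cO(K)\otimes\wedge^j(\bar\fu_\fk\oplus\bar\q_\p)\otimes X^\#\right)^{K_L}.
\]
Its homology is $\cL_j(X)$; see \cite[Chapter II]{KV}. For a $K$-module $E$,
the Poincar\'e--Birkhoff--Witt theorem gives
\begin{equation}\label{pbw}
 \oU(\g)\otimes_{\oU(\fk)}E\cong
 \oU(\h)\otimes_{\oU(\fk_H)}\left(\Sym(\p/\p_H)\otimes E\right)
\end{equation}
as $(\h,K_H)$-modules. So each $\mathsf C_j(X)$ is a projective
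$(\h,K_H)$-module.

Define $\Phi_i(X)$ to be the homology in degree $s+i$ of the complex of
$(\h,K_H)$-coinvariants of $\mathsf C_\bullet(X)$. The terms of this finite
complex are exact functors of $X$, so $\Phi$ is a $\delta$-functor. By (V1),
$\mathsf C_\bullet(I_L(\delta,\nu))$ is a complex of projectives which is
quasi-isomorphic to $I(\sigma,\nu)$ placed in degree $s$. This proves (1).

Now let $X$ have a good filtration. Filter $\mathsf C_\bullet(X)$ by the sum of
three degrees: the order in $\p$ of the first factor, the number of factors
from $\bar\q_\p$ in the exterior power, and the degree in $X$. The differential
preserves this filtration. Its terms containing a bracket of two elements of
$\bar\q_\p$ lower the degree by two, and all other terms survive in the graded
complex.

Thus $\gr\mathsf C_\bullet(X)$ is the complex of $K_L$-invariants in the
homology complex of $\bar\fu_\fk$, with coefficients in $\cO(K)$ tensored with
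the Koszul complex
\[
   \Sym(\p)\otimes\wedge^\bullet\bar\q_\p\otimes\gr X^\#.
\]
Since $\Sym(\p)$ is free over $\Sym(\bar\q_\p)$, this Koszul complex resolves
\[
   N':=\Sym(\p)\otimes_{\Sym(\bar\q_\p)}\gr X^\#.
\]
The annihilator of $\bar\fu_\p$ in $\p$ is $\bar\q_\p$. So $N'$ is the pull-back
of $\gr X^\#$ along $\bar\q_\p\to\p_L$.

By Poincar\'e duality, the homology complex of $\bar\fu_\fk$ is its cohomology
complex, shifted by $s$ and twisted by $\wedge^s\bar\fu_\fk$. For a rational
$(K\cap\bar Q)$-module $E$, the complex
$(\cO(K)\otimes\wedge^\bullet\bar\fu_\fk^*\otimes E)^{K_L}$ computes the
cohomology of the associated sheaf on $K/(K\cap\bar Q)$. Finally,
$\wedge^{\rm top}\fu\otimes\wedge^s\bar\fu_\fk\cong\wedge^{\rm top}\fu_\p$.
We conclude that $\gr\mathsf C_\bullet(X)$ represents
\[
   \RG(Z,\cS(\gr X))[s]
\]
as a complex of $K$-equivariant $\Sym(\p)$-modules. Its terms are free over
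$\Sym(\p)$.

By \eqref{pbw}, the graded complex of the coinvariants is
$(\gr\mathsf C_\bullet(X)\otimes_{\Sym(\p_H)}\C)^{K_H}$. By freeness, it
represents $D(\gr X)[s]$. The filtration is bounded below and exhaustive, so
its spectral sequence converges. This proves Proposition \ref{deg}.\qed

\subsection{A projective self-extension}
The ring $\cO(\p_L)^{K_L}$ is finite over the image of $\cO(\fl)^L$. So there is
a system of parameters $f$ in this image. Lift $f_i$ to an element $z_i$ of the
center of $\oU(\fl)$, and adjust its constant term so that it annihilates
$I_L(\delta,\nu)$. Let $\mathcal C$ be the category of $(\fl,K_L)$-modules of
finite length annihilated by $z_1,\dots,z_r$. Put
\[
  P_\mu:=\left(\oU(\fl)\otimes_{\oU(\fk_L)}\mu\right)/(z_1,\dots,z_r).
\]
As $f$ is a regular sequence, the filtration generated by $\mu$ has
$\gr P_\mu\cong N_{\mu,f}$. Hence $P_\mu$ is finitely generated and admissible,
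and it belongs to $\mathcal C$.

For a module $X$ of finite length, normalize the action of $\fa$ on
$H_j(\n,X^\vee)$ by subtracting $\rho(\n)$. Let $E(X)$ be the dual of the
generalized eigenspace of $(T,\fa)$ in $H_0(\n,X^\vee)$ for the eigenvalue
$(\delta^{-1},-\nu)$.

We claim that $E$ is exact. It suffices to show that this eigenvalue does not
occur in $H_1(\n,X^\vee)$. Suppose that it does. By the Casselman--Osborne
theorem, we may assume that $X$ has generalized infinitesimal character
$\Lambda:=d\delta+\nu$. By \cite[Proposition 2.32]{HS}, $H_0(\n,X^\vee)$ has an
$\fa$-weight $-\nu-\beta$, where $\beta$ is a nonempty sum of roots of $\n$.
The Casselman--Osborne theorem then gives $(w\Lambda-\Lambda)|_\fa=\beta$ for
some element $w$ of the Weyl group of $(\fl,\fc)$. But $\Lambda$ has dominant
real part, since $d\delta$ is central. So the real part of $w\Lambda-\Lambda$ is
a nonpositive combination of positive roots. This contradiction proves the
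claim.

Let $F$ be a finite dimensional $\fa$-module with the single generalized weight
$\nu$. Frobenius reciprocity, applied to contragredients, gives
\begin{equation}\label{frob}
  \Hom_{\fl,K_L}(I_L(\delta,F),X)\cong\Hom_\fa(F,E(X)).
\end{equation}
The element $z_i$ acts on $I_L(\delta,F)$ through an element
$\zeta_i\in\Sym(\fa)$ with leading term $f_i|_\fa$. By naturality of
\eqref{frob}, it acts on $E(X)$ through $\zeta_i$ as well.

Take $F$ to be the local component at $\nu$ of the finite dimensional algebra
$\Sym(\fa)/(\zeta_1,\dots,\zeta_r)$, and put $\tilde I:=I_L(\delta,F)$. This is
a nonzero object of $\mathcal C$, and it satisfies (2). For $X$ in
$\mathcal C$, the right side of \eqref{frob} is $E(X)$. Thus $\tilde I$ is
projective in $\mathcal C$.

By (V3), $\tilde I$ is generated by its $K_L$-types in $\cF(\delta)$. It is
therefore a quotient of a finite sum of modules $P_\mu$, and by projectivity it
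is a direct summand. This proves Proposition \ref{summand}.\qed

\section{A dimension estimate}\label{dim}

Throughout this section we assume \eqref{ST}.

\subsection{Centralizers of tori}
The complexity of an irreducible variety under a group is the codimension of a
general orbit. The complexity of $G/H$ under a Borel subgroup equals that of
$\cB_G$ under $H$. It is zero exactly when $G/H$ is spherical.

\begin{lem}\label{num}
The complexity of $\cB_G$ under $H$ is $c$. If $S$ is a subtorus of $H$, with
centralizers $G'$ in $G$ and $H'$ in $H$, then
\[
   \dim\cB_{G'}-\dim(H'/S)\leq c.
\]
\end{lem}

\begin{proof}
By \cite{Kn,Pan}, the action of $H$ on $\h^\perp$ has a reductive generic
stabilizer $R$, and twice the complexity is
\[
  \dim G-\rk G-2\dim H+\dim R+\rk R.
\]
For a general $y$ fixed by $R$, we have $\h^\perp=[\h,y]+(\h^\perp)^R$. A
nontrivial cocharacter of $R$ would therefore satisfy
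$\abs{\h^\perp}\leq\abs{\h}$, contrary to \eqref{ST}. So $R$ is finite, and the
first assertion follows.

Let $\cB'\cong\cB_{G'}$ be a component of the fixed point set of $S$ in $\cB_G$.
For $x\in\cB'$ we have $(\h\cdot x)^S=\h'\cdot x$. So each $H$-orbit meets
$\cB'$ in finitely many $H'$-orbits, each of dimension at most $\dim(H'/S)$.
The closure of $H\cdot\cB'$ thus has complexity at least
$\dim\cB'-\dim(H'/S)$. By Vinberg's theorem \cite{Vi}, the complexity of an
irreducible $H$-stable subvariety of $\cB_G$ is at most that of $\cB_G$.
\end{proof}

\subsection{Closed orbits}
A point is called \emph{polystable} if it is semistable and its orbit is closed
in the semistable locus. Its stabilizer is then reductive. It is \emph{stable}
if moreover the stabilizer is finite. A torus fixing a semistable point acts
trivially on the fiber of the polarization at that point.

\begin{lem}\label{luna}
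Let $H\rtimes\la\theta\ra$ act on a variety which is projective over an affine
variety, and fix an equivariant ample line bundle. If a point fixed by $\theta$
is polystable for $K_H$, then it is polystable for $H$.
\end{lem}

\begin{proof}
After squaring the line bundle, the point lifts to a $\theta$-fixed point
$\hat z$ of the affine cone. Polystability means that the orbit of $\hat z$ is
closed. By Luna's theorem \cite{Lu}, the orbit under a reductive group of a
point fixed by a reductive subgroup is closed if and only if its orbit under
the centralizer of that subgroup is closed. Apply this to
$\la\theta\ra\subset H\rtimes\la\theta\ra$.
\end{proof}

\subsection{The estimate}
Let $Y\subset Z$ be the set of points $z=[k,\eta]$ such that
$\xi(z)\in\h^\perp$ and the component of $\eta$ in $\p_L$ is nilpotent. Put
$J:=K_H^\circ$, and let
\[
   \varpi:Z^\sst\to Z^\sst\git J
\]
be the quotient map for the polarization $\cA_\lambda$.

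\begin{prp}\label{est}
We have $\dim\varpi(Y\cap Z^\sst)\leq c$.
\end{prp}

The proof uses only that $Q$ is $\theta$-stable and that $\lambda$ is as in
(V2). In particular it is valid for $Q=G$ and $\lambda=0$.

\begin{proof}
The variety $Z$ is closed in $\tilde Z:=G\times^{\bar Q}\bar\q$. It is fixed
pointwise by the involution
\[
   \iota[g,\eta]:=[\theta g,-\theta\eta].
\]
For a nilpotent $L$-orbit $O$ which meets $\p_L$, put
\[
   \tilde Z_O:=G\times^{\bar Q}(O+\bar\fu).
\]
This is the Hamiltonian reduction of $T^*G\times O$ by $\bar Q$. It is a smooth
symplectic $G$-variety, its moment map is the action map $\xi$ to $\g$, and
$\iota$ acts on it anti-symplectically. Finitely many of the $\tilde Z_O$ cover
$Y$.

Every point of $\varpi(Y\cap Z^\sst)$ is the image of a $J$-polystable point
$z\in Y$. By Lemma \ref{luna}, the stabilizer $H_z$ is reductive. It is
$\theta$-stable, so it has a $\theta$-stable maximal torus $S$. With $G'$ and
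$H'$ as in Lemma \ref{num}, the group $H'_z/S$ is finite.

Choose a $\theta$-stable maximal torus of $H$ containing $S$. Then $S$ is the
identity component of the stabilizer of $z$ in this torus. There are finitely
many $J$-conjugacy classes of $\theta$-stable maximal tori, and a torus acting
on a variety has finitely many stabilizers. So only finitely many $S$ occur, up
to $J$-conjugacy.

It therefore suffices to fix $S$ and $O$, and to bound the image of an
irreducible component $\Sigma$ of
\[
   \{z\in Y\cap\tilde Z_O^{\,S}\mid H'_z/S\textrm{ is finite}\}.
\]

The fixed locus $\tilde Z_O^{\,S}$ is smooth and symplectic. Each of its
components lies over some $G'/Q'$, where $Q'=L'U'$ is a parabolic subgroup of
$G'$. The fibers are contained in the sum of $\fu'$ and the nilpotent cone of
$\fl'$. Hence
\[
  \dim\tilde Z_O^{\,S}\leq2\dim U'+2\dim\cB_{L'}=2\dim\cB_{G'}.
\]

Let $z$ be a general point of $\Sigma$. The space $T_z\Sigma$ is isotropic,
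because it is fixed by $\iota$. The moment map of $H'$ vanishes on $\Sigma$. So
$\h'\cdot z$ is isotropic and orthogonal to $T_z\Sigma$. Moreover
\[
  T_z\Sigma\cap\h'\cdot z\subset(\h'\cdot z)^\iota=\h'_\fk\cdot z .
\]
Since $T_z\Sigma+\h'\cdot z$ is isotropic, we obtain
\[
  \dim\Sigma+\dim(H'/S)-\dim(\h'_\fk\cdot z)\leq\dim\cB_{G'}.
\]
The group $(H'\cap K)^\circ$ preserves $\Sigma$, and $\varpi$ is constant on its
orbits. So the image of $\Sigma\cap Z^\sst$ has dimension at most
$\dim\Sigma-\dim(\h'_\fk\cdot z)$. This is at most $c$, by Lemma \ref{num}.
\end{proof}

\section{Proof of Proposition \ref{van}}\label{geo}

\subsection{The quantization theorem}
Let the connected reductive group $J$ act on a smooth variety $X$, with
canonical bundle $\omega_X$. Let $\gamma$ be a cocharacter of $J$ fixing
$x\in X$. For an equivariant line bundle $\cA$, let $\wt\cA_x$ be the weight of
$\gamma$ on the fiber. The \emph{centered weights} of an equivariant vector
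bundle $\cV$ at $x$ are the numbers
\[
   w-\tfrac12\wt\omega_{X,x},
\]
where $w$ runs through the weights of $\gamma$ on $\cV_x$. Put
\[
   b(\gamma,x):=\tfrac12\left(\abs{T_xX}-\abs{\operatorname{Lie}J}\right).
\]

The following is the quantization theorem of Teleman \cite[Section 2]{Te}, in
the form given in \cite[Theorem 3.29]{HL}.

\begin{lem}\label{quant}
Assume that $X$ is projective over an affine variety, and let $\cA$ be an ample
equivariant rational line bundle. Suppose that, whenever $\gamma$ fixes $x$ and
$\wt\cA_x<0$, all centered weights of $\cV$ at $x$ are less than $b(\gamma,x)$.
Then restriction gives an isomorphism
\[
   \RG(X,\cV)^J\cong\RG(X^\sst,\cV)^J .
\]
\end{lem}

To compare with those references, let $x$ lie in the center of a Kempf--Ness
stratum with cocharacter $\gamma$. Then $\wt\cA_x<0$. The normal space of the
stratum at $x$ is the negative weight part of $T_xX$, modulo that of
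$\operatorname{Lie}J$. The weight of the determinant of the conormal space is
therefore $b(\gamma,x)+\frac12\wt\omega_{X,x}$. The hypothesis in the references
is that all weights of $\cV_x$ are less than this number.

\subsection{The weights on $Z$}
We return to $J=K_H^\circ$. Fix $\mu\in\cF(\delta)$, and let $\cE$ be the vector
bundle $\cS(\mu\otimes\cO(\p_L))$ on $Z$.

\begin{lem}\label{weights}
Let $\gamma$ be a cocharacter of $J$ fixing $z\in Z$. Every centered weight of
$\cE\otimes\wedge^j\p_H$ at $z$ has the form $\wt(\cA_\lambda)_z+w$, where
\[
  \abs{w}\leq b(\gamma,z)-\tfrac14\left(\abs{\g}-2\abs{\h}\right).
\]
\end{lem}

\begin{proof}
For the computation on $Z$ we conjugate by $K$, so that $z$ lies over the base
point and $\gamma$ lies in $K_L$. Then $T_zZ$ has the weights of
$\fu_\fk\oplus\bar\fu_\p\oplus\p_L$. Hence
\[
  \tfrac12\wt\omega_{Z,z}=\la\rho(\fu_\p)-\rho(\fu_\fk),\gamma\ra
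\]
and
\[
  \abs{T_zZ}=\abs{\fu}+\abs{\p_L}
  =\tfrac12\left(\abs{\g}+\abs{\p_L}-\abs{\fk_L}\right).
\]
The fiber $\cE_z$ is $\mu\otimes\wedge^{\rm top}\fu_\p$. So the centered weights
of $\cE$ are $\la\lambda,\gamma\ra+u$, with $u$ as in Lemma \ref{fine}.

Since $\p_H$ is self-dual, the weights of $\wedge^j\p_H$ have absolute value at
most $\frac12\abs{\p_H}$. Therefore
\[
  \abs w\leq\tfrac14\left(\abs{\p_L}-\abs{\fk_L}\right)+\tfrac12\abs{\p_H}.
\]
On the other hand,
\[
  b(\gamma,z)=\tfrac14\abs\g+\tfrac14\left(\abs{\p_L}-\abs{\fk_L}\right)
  -\tfrac12\abs{\fk_H}.
\]
The lemma follows by subtraction.
\end{proof}

\subsection{A Cohen--Macaulay property}
The next lemma is a variant of the criterion of \cite{VdB} for modules of
covariants.

\begin{lem}\label{CM}
Let $Z'$ be a smooth affine $J$-variety of pure dimension, and let $\cV$ be an
equivariant vector bundle on it. Suppose that, whenever a nontrivial
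cocharacter $\gamma$ fixes $z\in Z'$, all centered weights of $\cV$ at $z$ have
absolute value less than $b(\gamma,z)$. Then the $\cO(Z')^J$-module
\[
   M:=\Gamma(Z',\cV)^J
\]
is either zero or Cohen--Macaulay of pure dimension $\dim Z'-\dim J$.
\end{lem}

\begin{proof}
Put $X:=Z'\times\cB_J$ and $m:=\dim\cB_J$. A maximal torus of $J$ has finitely
many stabilizers on $Z'$. Choose a regular dominant weight $\kappa$ which is
nontrivial on the identity component of each one of positive dimension, and
polarize $X$ by $\kappa$.

The stabilizer of a polystable point of $X$ is reductive and lies in a Borel
subgroup. Its identity component is thus a torus, on which $\kappa$ must be
trivial. By the choice of $\kappa$, it is the trivial torus. So every
semistable point is stable. The quotient $\mathcal X:=[X^\sst/J]$ is then a
smooth Deligne--Mumford stack, proper over $Z'\git J$. It is empty or of pure
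dimension $\dim Z'+m-\dim J$.

At a fixed point $y\in\cB_J$, the centered weights of $\cO_{\cB_J}$ and of
$\omega_{\cB_J}$ have absolute value at most $\frac12\abs{T_y\cB_J}$. The
centered weights of $\cV^\vee\otimes\omega_{Z'}$ are the negatives of those of
$\cV$. So Lemma \ref{quant} applies on $X$ both to $\cV$ and to
$\cV^\vee\otimes\omega_X$. Since $J$ is unimodular, $\omega_X$ descends to
$\omega_{\mathcal X}$. We obtain
\[
  \RG(\mathcal X,\cV)\cong M,\qquad
  \RG(\mathcal X,\cV^\vee\otimes\omega_{\mathcal X})\cong M'[-m],
\]
where $M':=\Gamma(Z',\cV^\vee\otimes\omega_{Z'})^J$.

Let $\omega^\bullet$ be the normalized dualizing complex of $Z'\git J$.
Grothendieck duality for $\mathcal X\to Z'\git J$ (see \cite{Ni}) gives
\[
  \mathrm{RHom}(M,\omega^\bullet)\cong M'[\dim Z'-\dim J].
\]
This complex is concentrated in one degree, which is the assertion.
\end{proof}

\subsection{End of proof of Proposition \ref{van}}
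Since $K_H/J$ is finite, it suffices to treat $J$-invariants. The sheaf
$\cS(N_{\mu,f})$ is resolved by the tensor product of $\cE$ with the Koszul
complex of $f$. So we must study the complex with terms
\[
  \cV_j:=\cE\otimes\wedge^j(\p_H\oplus\C^r),\qquad
  0\leq j\leq n:=\dim\p_H+r,
\]
where $J$ acts trivially on $\C^r$. This complex is exact outside $Y$.

By \eqref{ST} and Lemma \ref{weights}, each $\cV_j$ satisfies the hypothesis of
Lemma \ref{quant}. Therefore
\begin{equation}\label{red}
  \RG(Z,\cV_\bullet)^J\cong\RG(Z^\sst\git J,\mathcal M_\bullet),\qquad
  \mathcal M_j:=\varpi_*(\cV_j|_{Z^\sst})^J .
\end{equation}

If $\gamma$ fixes $z\in Z^\sst$, then $\wt(\cA_\lambda)_z=0$. By Lemma
\ref{weights}, we may thus apply Lemma \ref{CM} to the inverse image of any
affine open subset of $Z^\sst\git J$. So each $\mathcal M_j$ is zero or
Cohen--Macaulay of pure dimension
\[
   \dim Z-\dim J=c+n.
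\]
The homology sheaves of $\mathcal M_\bullet$ are supported on
$\varpi(Y\cap Z^\sst)$. By Proposition \ref{est}, this set has dimension at
most $c$.

Suppose that $H_i(\mathcal M_\bullet)\neq0$ for some $i>0$. Take $i$ maximal,
and localize at an associated point of this sheaf. The closure of that point
has dimension at most $c$. So every localized $\mathcal M_j$ has depth at least
$n$.

The acyclicity lemma of Peskine and Szpiro \cite{PS} states that if the $j$-th
term of a finite complex has depth at least $j$ for all $j$, then its highest
nonzero homology module in positive degree has positive depth. This is
impossible at an associated point.

Hence $\mathcal M_\bullet$ is quasi-isomorphic to a sheaf in degree zero. The
complex \eqref{red} then has no cohomology in negative degrees. This proves
Proposition \ref{van}.\qed

\section{Proof of Theorem \ref{C}}\label{mult}

Assume \eqref{ST}. Under \eqref{MF}, the moment map $G\cdot x\to\h^*$ of a
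general orbit is submersive along its zero fiber. That fiber then has dimension
$2\dim\cB_G-\dim H$, and it also has dimension $\dim H$. So $c=0$. By Lemma
\ref{num}, $c=0$ in the spherical case as well. We assume from now on that
$c=0$.

\subsection{Independence of $\nu$}
By Proposition \ref{est} with $Q=G$, the quotient by $K_H$ of the nilpotent cone
of $\p\cap\h^\perp$ is finite. By the graded Nakayama lemma,
$\cO(\p\cap\h^\perp)^{K_H}$ is finite over $\cO(\p)^K$.

Put $R_L:=\cO(\p_L)^{K_L}$. By \cite{KR}, this is a polynomial ring over which
$\cO(\p_L)$ is free. The ring $\cO(\p)^K$ acts on $\cO_Z$ through $R_L$, and
$\xi$ is proper. Hence, for every $N$, the cohomology of $D(N)$ is finitely
generated over $R_L$. If $N$ is supported over finitely many points of
$\operatorname{Spec}R_L$, this cohomology is finite dimensional. We then denote
its Euler characteristic by $e(N)$. The function $e$ is additive.

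Put $m(\sigma,\nu):=\dim\Hom_{\h,K_H}(I(\sigma,\nu),\C)$. Theorem \ref{B} and
Proposition \ref{deg} give
\[
   m(\sigma,\nu)=e(\gr I_L(\delta,\nu)).
\]

Fix $\mu\in\cF(\delta)$. For $x\in\fa$, let $\cO_x$ be the coordinate ring of the
scheme-theoretic fiber of $\p_L\to\operatorname{Spec}R_L$ through $x$. As a
$K_L$-module it does not depend on $x$, and it is isomorphic to $\cO(K_L/T)$.
By (V3), the $K_L$-module $\mu\otimes\cO_0$ is therefore a sum of $\dim\mu$
copies of $I_L(\delta,\nu)$.

The class of an equivariant coherent sheaf on the nilpotent cone of $\p_L$ in
the Grothendieck group is determined by its $K_L$-character \cite{AV}. Thus
\[
   \dim\mu\cdot m(\sigma,\nu)=e(\mu\otimes\cO_0).
\]
The right side does not involve $\nu$. This proves part (1).

The complex $D(\mu\otimes\cO(\p_L))$ is perfect over $R_L$, and its derived
fibers are the complexes $D(\mu\otimes\cO_x)$. Their Euler characteristics are
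all equal, so
\begin{equation}\label{generic}
   \dim\mu\cdot m(\sigma,\nu)=e(\mu\otimes\cO_x)\qquad\textrm{for all }x\in\fa.
\end{equation}

\subsection{The general fiber}
Let $\fc^\circ$ be the set of elements of $\fc$ which are regular in $\fl$. Put
\[
   \mathfrak X:=G\times^{C\bar U}(\fc^\circ+\bar\fu).
\]
This is the base change of $\tilde Z$ along $\fc^\circ\to\fl\git L$, so it is
projective over $\g\times\fc^\circ$. Its fiber $\mathfrak X_x$ over
$x\in\fc^\circ$ is symplectic of dimension $2\dim\cB_G$, with moment map $\xi$.
If $x$ is regular in $\g$, then $\xi$ identifies $\mathfrak X_x$ with
$G\cdot x$.

For $x\in\fa\cap\fc^\circ$, the involution $\iota$ acts anti-symplectically on
$\mathfrak X_x$. The subvariety
\[
   Z_x:=K\times^{T(\bar U\cap K)}(x+\bar\fu_\p)
\]
of $Z$ is a union of components of its fixed locus. The sheaf
$\cS(\mu\otimes\cO_x)$ is $\cE|_{Z_x}$.

A rational character $\lambda'$ of $C$ close to $\lambda$ defines an ample class
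on $\mathfrak X$. We now choose $x$ and a $\theta$-invariant $\lambda'$. The
maximal tori of the stabilizers in $H$ of points of $\mathfrak X$ fall into
finitely many conjugacy classes. So only finitely many subtori $\bar S$ of $C$
are $G$-conjugate to one of them. Since $\fc=\ft\oplus\fa$, we can choose $x$ and
$\lambda'$ so that no $\bar S\neq1$ among these is both orthogonal to $x$ and
killed by $\lambda'$.

Let $y=[g,\eta]\in\mathfrak X_x$ be $H$-polystable, with $\xi(y)\in\h^\perp$. Let
$S$ be a maximal torus of $H_y$, and let $\bar S$ be the image in $C$ of
$g^{-1}Sg\subset C\bar U$. The condition $\xi(y)\in\h^\perp$ shows that $\bar S$
is orthogonal to $x$. Semistability shows that it is killed by $\lambda'$. So
$S=1$, and $y$ is stable.

Let $Y_x$ be the set of points $z\in Z_x$ which are $K_H$-semistable for
$\lambda'$ and satisfy $\xi(z)\in\h^\perp$. By Lemma \ref{luna} and the last
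paragraph, the closed $K_H$-orbits in $Y_x$ consist of $H$-stable points. They
have the maximal possible dimension, so all orbits in $Y_x$ are closed.

At an $H$-stable point, the moment map $\mathfrak X_x\to\h^*$ is submersive.
Taking fixed points of $\iota$, we see that $Z_x\to\p_H^*$ is submersive along
$Y_x$. So $Y_x$ is smooth of dimension $\dim\cB_G-\dim\p_H=\dim K_H$. It is
thus a finite union of orbits $K_Hz_1,\dots,K_Hz_\ell$, and $\cK$ resolves its
structure sheaf on $Z_x^\sst$.

The tangent spaces of $Z_x$ and $Z$ have the same nonzero weights, so Lemma
\ref{weights} holds on $Z_x$. The function
$\abs{\g}_\gamma-2\abs{\h}_\gamma$ is linear on the cones of a finite rational
fan. By \eqref{ST}, it is at least a positive multiple of the length of
$\gamma$. So if $\lambda'$ is close enough to $\lambda$, Lemma \ref{quant}
applies on $Z_x$ with the polarization $\lambda'$. Together with
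\eqref{generic}, it gives
\begin{equation}\label{formula}
   m(\sigma,\nu)=\frac{1}{\dim\mu}\sum_{i=1}^{\ell}
   \dim\left(\cE_{z_i}\right)^{\operatorname{Stab}_{K_H}(z_i)} .
\end{equation}

\subsection{End of proof of Theorem \ref{C}}
Assume \eqref{MF}. Let $\mathfrak Y\subset\mathfrak X$ be the set of $H$-stable
points $y$ with $\xi(y)\in\h^\perp$. The map $\mathfrak Y\to\fc^\circ$ is smooth
of relative dimension $\dim H$, by the submersivity noted above. By \eqref{MF},
its general fiber is empty or a single free orbit.

The same is true of every fiber. Indeed, $\mathfrak Y/H$ is separated, and its
map to $\fc^\circ$ is open in the classical topology. Two distinct points in one
fiber would give two distinct points in a general fiber. Next, let $F$ be the
finite stabilizer of a point $y\in\mathfrak Y$. An $F$-stable slice to the orbit
at $y$ maps to $\fc^\circ$ by an $F$-invariant local isomorphism. So $F$ fixes
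the slice near $y$. It then fixes points in general fibers, and hence $F=1$.

It follows that $Y_x$ lies in one free $H$-orbit. If $z$ and $hz$ both belong to
$Y_x$, then
\[
   \theta(h)z=\iota(hz)=hz,
\]
so $h\in K_H$. Thus $\ell\leq1$, and the stabilizers in \eqref{formula} are
trivial. Since $\cE$ has rank $\dim\mu$, we obtain
\[
   m(\sigma,\nu)=\ell\leq1.
\]

Finally, let $\pi$ be an irreducible Casselman--Wallach representation of
$G(\R)$. Its $K$-finite vectors are dense, and they form a quotient of some
$I(\sigma,\nu)$. Hence $\Hom_{H(\R)}(\pi,\C)$ embeds in
$\Hom_{\h,K_H}(I(\sigma,\nu),\C)$. This proves Theorem \ref{C}.\qed

\end{document}
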